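\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Global regularity for affine maximal graphs]{Global regularity for affine maximal graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the first boundary value problem for the affine maximal surface equation in two dimensions has a unique solution which is smooth up to the boundary.
\end{abstract}
\maketitle

\section{Introduction}

The affine Plateau problem, which goes back to Chern \cite{Ch} and Calabi \cite{Ca}, was solved in variational form by Trudinger and Wang in \cite{TW2}. It asks for an affine maximal surface with given boundary and given tangent planes along the boundary. For a graph over $\Omega\subset\R^2$ this is the first boundary value problem
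\begin{equation}\label{AM}
U^{ij}w_{ij}=0 \quad\mbox{in $\Omega$},\qquad w=(\det D^2u)^{-3/4},
\end{equation}
\begin{equation}\label{BC}
u=\varphi,\quad Du=D\varphi\quad\mbox{on $\p\Omega$},
\end{equation}
where $u$ is locally convex and $(U^{ij})$ is the cofactor matrix of $D^2u$. In \cite{TW2} the gradient condition is relaxed. One maximizes the affine area
$$\mathcal A(v)=\int_\Omega(\det D^2v)^{1/4}\,dx,$$
computed with the absolutely continuous part of $D^2v$, in the class $\mathcal S$ of locally convex functions $v\in C(\overline\Omega)$ that equal $\varphi$ on $\p\Omega$ and whose subgradients lie in $D\varphi(\overline\Omega)$. The following is a special case of their result.

\begin{thm}[Interior regularity]\label{int}
Let $\Omega\subset\R^2$ be a bounded smooth convex domain, and let $\varphi\in C^\infty(\overline\Omega)$ be uniformly convex. Then $\mathcal A$ has a unique maximizer in $\mathcal S$. It is smooth and locally uniformly convex in $\Omega$, and it solves \eqref{AM}.
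\end{thm}

This leaves open whether the maximizer has the prescribed tangent planes, and whether it is smooth up to the boundary. To our knowledge neither question has been settled. We answer both of them.

\begin{thm}[Global regularity]\label{main}
Let $\Omega\subset\R^2$ be a bounded smooth domain, and let $\varphi\in C^\infty(\R^2)$ satisfy $D^2\varphi>0$. Then \eqref{AM}, \eqref{BC} has a unique solution
$$u\in C^\infty(\overline\Omega)\quad\mbox{with}\quad D^2u>0\quad\mbox{in $\overline\Omega$}.$$
\end{thm}

\begin{rem}
Neither $\Omega$ nor $D\varphi(\Omega)$ has to be convex or simply connected. If $\Omega$ is convex, every uniformly convex $\varphi\in C^\infty(\overline\Omega)$ has an extension as in Theorem \ref{main}. In that case the hypothesis on the data is also necessary.
\end{rem}

\begin{cor}\label{cor}
The solution $u$ is the only maximizer of $\mathcal A$ in $\mathcal S$. In particular, the maximizer of Theorem \ref{int} belongs to $C^\infty(\overline\Omega)$ and satisfies \eqref{BC}.
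\end{cor}

Global regularity is known for the second boundary value problem, where $u$ and $w$ are given on $\p\Omega$; see Trudinger and Wang \cite{TW3}, and also \cite{CW}, \cite{L}. There the maximum principle bounds $\det D^2u$ from both sides. Under \eqref{BC} the boundary values of $w$ are unknown, and estimating them is the main difficulty. Our argument uses conformal coordinates, and we do not treat higher dimensions or surfaces that are not graphs.

We follow the scheme of Savin's proof of the global $W^{2,p}$ estimates for the Monge-Amp\`ere equation \cite{S2}. In that proof a largest interior section around each point is normalized, the interior estimate is applied in it, and its shape is read off from a section at a boundary point by the localization theorem of \cite{S1}. That theorem requires bounds on the determinant, so we first run the scheme backwards. An energy bound restricts the shape of the largest interior sections, and this in turn controls the boundary sections
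$$S_h(z)=\{x\in\overline\Omega:\ u(x)<l_z(x)+h\},\qquad z\in\p\Omega.$$
Here $l_z$ is the tangent plane of $\varphi$ at $z$.

\begin{thm}[Localization theorem]\label{loc}
Let $\Omega$, $\varphi$ be as in Theorem \ref{main}, and let $u\in C^\infty(\overline\Omega)$ solve \eqref{AM}, \eqref{BC} with $D^2u>0$ in $\overline\Omega$. Then for $z\in\p\Omega$ and $0<h\le1$
$$S_h(z)\subset B_{Ch^{1/10}}(z),$$
where $C$ depends only on $\Omega$ and $\varphi$. If moreover $\Lambda^{-1}\le\det D^2u\le\Lambda$, then
$$\overline\Omega\cap B_{ch^{1/2}}(z)\subset S_h(z)\subset B_{Ch^{1/2}}(z),$$
with constants that depend also on $\Lambda$.
\end{thm}

The first part and a maximum principle give $\det D^2u\ge c$. The bound $\det D^2u\le C$ comes from an integral equation for the conformal parametrization of the boundary, in the spirit of Douglas \cite{D}. The second part then allows us to run the scheme of \cite{S2} in its original direction and bound $D^2u$.

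\section{Proof of Theorem \ref{loc}}

Throughout, $u$ is a solution as in Theorem \ref{loc}. After changing $\varphi$ outside a large ball we may suppose that the eigenvalues of $D^2\varphi$ lie between two positive constants on $\R^2$. The letters $c$, $C$ stand for positive constants determined by these two, by $\Omega$, and by bounds for finitely many derivatives of $\varphi$. We call them universal, and we write $a\sim b$ if $ca\le b\le Ca$.

Extend $u$ by $\varphi$ outside $\Omega$. The extension is $C^{1,1}$ and uniformly convex, so $y=Du(x)$ is a homeomorphism of $\R^2$. It agrees with $D\varphi$ outside $\Omega$, hence it maps $\Omega$ onto $\Omega^*:=D\varphi(\Omega)$. In particular $|Du|\le C$ near $\overline\Omega$, and the Legendre transforms $u^*$, $\varphi^*$ agree outside $\Omega^*$. Let $d$, $d^*$ be the distances to the complements of $\Omega$, $\Omega^*$. Comparison with the tangent plane at a nearest boundary point gives
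\begin{equation}\label{below}
u\ge\varphi-Cd^2,\qquad u^*\ge\varphi^*-C(d^*)^2.
\end{equation}

Since $U^{ij}$ is divergence free, \eqref{AM} reads $\p_{ij}(wU^{ij})=0$. We multiply by $u-\varphi$ and integrate by parts twice:
$$\int_\Omega wU^{ij}\varphi_{ij}=2\int_\Omega(\det D^2u)^{1/4}\le2|\Omega|^{3/4}|\Omega^*|^{1/4}.$$
The trace of $U^{ij}$ is $\Delta u$, therefore
\begin{equation}\label{energy}
\int_\Omega w\,\Delta u\le C,\qquad\mbox{and also}\quad\int_\Omega\Delta u=\int_\Omega\Delta\varphi\le C.
\end{equation}

Let $g=u_{ij}\,dx_idx_j$. We denote its gradient, scalar product and Laplacian by $\nabla$, $\langle\cdot,\cdot\rangle$, $\Delta_g$, and $|\nabla f|$ is measured in $g$. Set
$$N:=(\det D^2u)^{-1/4},\qquad L:=u^{ij}\p_{x_i}\p_{x_j},\qquad L^*:=u_{ij}\p_{y_i}\p_{y_j}.$$
Writing $\Delta_g$ in the $x$ and in the $y$ coordinates we find
$$L=\Delta_g-2\langle\nabla\log N,\nabla\,\cdot\,\rangle,\qquad L^*=\Delta_g+2\langle\nabla\log N,\nabla\,\cdot\,\rangle.$$
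As $w=N^3$, we have $Lw=3N^2\Delta_gN$. Thus \eqref{AM} says that $\Delta_gN=0$, and then for any function $f$
\begin{equation}\label{conj}
\Delta_g(Nf)=NL^*f,\qquad \Delta_g(f/N)=N^{-1}\left(Lf+2f|\nabla\log N|^2\right).
\end{equation}
In particular $N$, $Ny_1$, $Ny_2$ are harmonic for $g$. This is the classical fact that the affine conormal of an affine maximal surface is harmonic, see \cite{Ca}.

We recall the interior estimate for solutions with pinched determinant.

\begin{lem}\label{known}
Let $v$ be a smooth convex solution of \eqref{AM} in $B_1\subset\R^2$ with $|v|\le\Lambda$ and $\Lambda^{-1}\le\det D^2v\le\Lambda$. Then $cI\le D^2v\le CI$ and $|D^3v|\le C$ in $B_{1/2}$, with constants depending only on $\Lambda$.
\end{lem}

Indeed, in the plane these hypotheses give a modulus of strict convexity \cite{H}. Then $w$ is H\"older continuous by \cite{CG}, $v\in C^{2,\alpha}$ by \cite{C1}, and Schauder theory applies; see \cite{TW1}. In a normalized section no hypothesis on the determinant is needed.

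\begin{lem}\label{normal}
Let $S$ be convex with $B_{1/4}\subset S\subset B_3$. Let $v$ be a smooth, uniformly convex solution of \eqref{AM} in $\overline S$ with
$$v=0\quad\mbox{on $\p S$},\qquad v(0)=-1,\qquad v\ge-3.$$
Then $cI\le D^2v\le CI$ in $B_{1/32}$, with absolute constants.
\end{lem}

\begin{proof}
In this proof $w$, $U^{ij}$, $N$, $g$ refer to $v$. Let
$$\zeta=\left(\tfrac1{36}(|x|^2-9)-v\right)^+.$$
Then $\zeta=0$ on $\p S$ and $\zeta\le3$. Also $\zeta\ge1/4$ in $B_{1/8}$, because $v\le-1/2$ there. Testing the equation with $\zeta^2$ gives $\int\zeta wU^{ij}\zeta_{ij}\le0$. With $W=(1+|Dv|^2)^{1/2}$ we obtain
$$\int_{B_{1/8}}N^3\Delta v\le C\int_S(\det D^2v)^{1/4}\le C\Big(\int_S\frac{\det D^2v}{W^3}\Big)^{1/4}\Big(\int_SW\Big)^{3/4}\le C.$$
The last two integrals are the total curvature and the area of a bounded convex surface. Since $|Dv|\le C$ in $B_{1/8}$, the integrals of $\Delta v$ and of $N^{-4}$ over this ball are bounded as well. By H\"older's inequality so is the integral of $N^2\Delta v$.

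The Dirichlet integral of a function $\chi$ in the metric $g$ is $\int N^2U^{ij}\chi_i\chi_j\,dx$. Taking for $\chi$ a cutoff function, we see that the ring $B_{1/8}\setminus\overline B_{1/16}$ has conformal modulus at least $c$. Map $(B_{1/8},g)$ conformally onto the unit disc, fixing $0$. By Gr\"otzsch's theorem \cite{A}, the image of $B_{1/16}$ lies in $B_{1-c}$. Harnack's inequality then gives $\sup N\le C\inf N$ in $B_{1/16}$.

Now $N^3\Delta v\ge2N$ shows that $\inf N\le C$, and the bound for $\int N^{-4}$ shows that $\sup N\ge c$. Hence $\det D^2v\sim1$ in $B_{1/16}$, and Lemma \ref{known} applies.
\end{proof}

For $p\in\Omega$ consider the symmetric convex sets (Macbeath regions)
$$E_h(p):=\{x\in\R^2:\ u(p+x)+u(p-x)-2u(p)<2h\}.$$
They increase with $h$, and $tE_h\subset E_{th}$ for $0<t\le1$. Let $\bar h=\bar h(p)$ be the largest $h$ with $E_h(p)\subset B_{d(p)/4}$, and let $b=b(p)$ be the inradius of $E_{\bar h}(p)$.

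\begin{lem}[Largest interior sections]\label{sect}
With $d=d(p)$ we have
$$\det D^2u(p)\sim\Big(\frac{\bar h}{bd}\Big)^2,\qquad cd^5\le\frac{\bar h}b\le C.$$
In particular $\det D^2u\le Cd^{-2}$ in $\Omega$.
\end{lem}

\begin{proof}
Translate $p$ to the origin and write $E=E_{\bar h}(p)$. The graph of $u$ contains no line. By \cite{C2} there is therefore an affine function $l$ with $l(0)=u(0)+\bar h$ such that $S=\{u<l\}$ has its center of mass at $0$. Then $-S\subset2S$, hence $\frac12S\subset S\cap(-S)\subset E$.

Let $v=u-l$. For $x\in S$ we have $-\bar h=v(0)\le\frac13v(x)+\frac23v(-x/2)$, so $v\ge-3\bar h$. For $x\in E$ we have $v(x)+v(-x)<0$, so $v(x)<3\bar h$ and $v(x/4)<0$. Thus
$$\tfrac14E\subset S\subset2E\subset B_{d/2}.$$
By John's lemma there is a linear map $T$ with $B_1\subset T^{-1}E\subset B_{\sqrt2}$. Its singular values are comparable to $d$ and $b$. We apply Lemma \ref{normal} to $v(Tx)/\bar h$. It shows that the eigenvalues of $D^2u$ are comparable to $\bar h/d^2$ and $\bar h/b^2$ in the ellipse $TB_{1/32}$, whose area is comparable to $bd$.

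This proves the first assertion, and \eqref{energy} gives
$$C\ge bd\,\Big(\frac{bd}{\bar h}\Big)^{3/2}\frac{\bar h}{b^2}=d^{5/2}\Big(\frac b{\bar h}\Big)^{1/2}.$$
Finally $\bar h\le Cb$, since $u$ is Lipschitz.
\end{proof}

Given $z\in\p\Omega$, we subtract $l_z$ and make an affine change of variables with universal bounds, so that
\begin{equation}\label{norm}
z=0,\quad\varphi(0)=0,\quad D\varphi(0)=0,\quad D^2\varphi(0)=I,\quad\mbox{$e_2$ is the inner normal at $0$.}
\end{equation}
This preserves \eqref{AM} and $g$, and it multiplies $N$ by a constant comparable to $1$. Since $u$ is Lipschitz and equals $\varphi$ on $\p\Omega$, near the origin
\begin{equation}\label{above}
0\le u\le C(x_1^2+|x_2|).
\end{equation}

\medskip
\noindent{\it End of proof of Theorem \ref{loc}.}
Assume \eqref{norm}. Let $0<|x|\le c_0$ and $h:=u(x)$, and suppose that $h\le c_0|x|^2$, with $c_0$ small. Put $p=x/2$. Then $u(p)\le h$, so \eqref{below} forces $p\in\Omega$ and $d(p)\ge c|x|$. Since $d(p)\le|p_2|+C|p|^2$, we also get $|x_2|\ge c|x|$.

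The point $x/2$ belongs to $E_h(p)$ and $|x/2|\ge d(p)$, therefore $\bar h\le h$. By \eqref{above} and convexity,
$$u(p\pm\tfrac12h^{1/2}e_1)\le\tfrac12u(x)+\tfrac12u(\pm h^{1/2}e_1)\le Ch.$$
So $E_{Ch}(p)$ contains $\pm x/2$ and $\pm\frac12h^{1/2}e_1$, and with them the disc $B_{ch^{1/2}}$. From $E_{\bar h}\supset\frac{\bar h}{Ch}E_{Ch}$ we conclude
\begin{equation}\label{key}
\bar h/b\le Ch^{1/2}.
\end{equation}
Lemma \ref{sect} now gives $h\ge c|x|^{10}$. This is trivially true if $h>c_0|x|^2$, and by convexity it extends to all $x\in\overline\Omega$. The first part is proved.

If $\det D^2u\sim1$, then $\bar h/b\sim d(p)$ by Lemma \ref{sect}, and \eqref{key} gives $u\ge c|x|^2$ in $\R^2$. Hence $S=\{x\in\R^2:u<h\}$ lies in $B_{Ch^{1/2}}$. By Alexandrov's maximum principle
$$h^2\le C\dist(0,\p S)\operatorname{diam}(S)\,|S|\le Ch^{3/2}\dist(0,\p S),$$
so $S$ contains $B_{ch^{1/2}}$. \qed

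\section{Proof of Theorem \ref{main}}

We prove a priori estimates, starting with two barriers of the type used in \cite{G}. Let $\rho$ be a smooth defining function of $\Omega$, positive inside, with $|D\rho|=1$ on $\p\Omega$. Let $\rho^*=\rho\circ(D\varphi)^{-1}$. Fix a universal $M$ with $D^2(M\varphi+\rho)\ge0$ in $\Omega$ and $D^2(M\varphi^*-\rho^*)\ge I$ in $\Omega^*$. For a large $K$ define
\begin{align*}
A_0&=\rho+M(\varphi-u), & A&=A_0+KA_0^2,\\
B_0&=\rho^*+M(u^*-\varphi^*), & B&=B_0-KB_0^2.
\end{align*}
Functions of $y$ are regarded as functions of $x$ through $y=Du(x)$. We work in
$$\Sigma_\delta:=\{x\in\overline\Omega:\ \rho^*(Du(x))\le\delta\}.$$

For $x\in\Sigma_\delta$ choose $z\in\p\Omega$ with $|y-D\varphi(z)|\le C\delta$. Then
$$u(x)-l_z(x)\le(y-D\varphi(z))\cdot(x-z)\le C\delta,$$
and Theorem \ref{loc} gives $|x-z|\le C\delta^{1/10}$. Consequently $|A_0|\le C\rho\le C\delta^{1/10}$, and
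$$D_xA_0=D\rho(z)+O(\delta^{1/10}),\qquad D_yB_0=(D^2\varphi(z))^{-1}D\rho(z)+O(\delta^{1/10}).$$
By \eqref{below}, $\rho^*/2\le B_0\le C\rho^*$ for small $\delta$. Note also that
$$\langle\nabla A,\nabla B\rangle=D_xA\cdot D_yB,\qquad LA_0\ge-2M,\qquad L^*B_0\le2M-\Delta u.$$
Thus, if $\delta$ is small depending on $K$, the following hold in $\Sigma_\delta$ with a universal $c_1$ independent of $K$:
\begin{equation}\label{AB1}
|A|\le\frac1{2K},\quad\frac{\rho^*}4\le B\le\frac1{2K},\quad\langle\nabla A,\nabla B\rangle\ge c_1,\quad|D_yB|\ge c_1,
\end{equation}
\begin{equation}\label{AB2}
LA\ge K|\nabla A|^2-3M,\qquad L^*B\le3M-\tfrac12\Delta u-K|\nabla B|^2.
\end{equation}

\begin{lem}[Lower bound]\label{lower}
We have $N\le C$, that is $\det D^2u\ge c$ in $\Omega$.
\end{lem}

\begin{proof}
The quotient
$$Q:=\frac A{N^2B}$$
is smooth in $\Sigma_\delta$ up to $\p\Omega$. On $\p\Omega$ we have $D^2u=D^2\varphi+t\,\nu\otimes\nu$ for some function $t$, where $\nu=D\rho$. Hence $\p_\nu A=1$ and
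$$\p_\nu B=1+t\,\nu\cdot(D^2\varphi)^{-1}\nu=\frac{\det D^2u}{\det D^2\varphi}.$$
It follows that $Q=N^2\det D^2\varphi$ on $\p\Omega$. On $\{\rho^*=\delta\}$, Lemma \ref{sect} gives
$$Q\le C\delta^{-1}\rho\,(\det D^2u)^{1/2}\le C\delta^{-1}.$$
Since $N$ is harmonic, it suffices to show that for a universal $K$ the maximum $Q_0>0$ of $Q$ in $\Sigma_\delta$ is attained on $\{\rho^*=\delta\}$.

Suppose it is attained at a point with $\rho^*<\delta$, possibly on $\p\Omega$. The function
$$Z:=Q_0NB-A/N=NB(Q_0-Q)\ge0$$
vanishes there together with its gradient. So $D^2Z$ is nonnegative on a half-plane of directions, hence on all directions, and $\Delta_gZ\ge0$. At this point put
$$\lambda=Q_0N^2,\qquad\mu=\max\{1,\lambda^{-1}\},\qquad V=\nabla A,\qquad W=\lambda\nabla B.$$
Then $A=\lambda B\ge0$ and $V-W=2A\nabla\log N$. By \eqref{conj} and \eqref{AB2}, the inequality $\Delta_gZ\ge0$ implies
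$$K|V|^2+K\lambda^{-1}|W|^2+2A|\nabla\log N|^2\le3M(1+\lambda).$$
As $\mu A=\max\{A,B\}\le1/(2K)$, the third term is at least $K\mu|V-W|^2$. The left side is therefore at least
$$K\mu\left(\min\{|V|,|W|\}^2+|V-W|^2\right)\ge\tfrac12K\mu\langle V,W\rangle\ge\tfrac14Kc_1(1+\lambda).$$
This is a contradiction once $K>12M/c_1$.
\end{proof}

By Lemmas \ref{known}, \ref{sect} and \ref{lower}, on each compact subset of $\Omega$ the metric $g$ is now uniformly equivalent to the Euclidean one, with bounded first derivatives. Fix a closed disc $\mathcal B\subset\Omega$ and let $G$ solve
$$\Delta_gG=0\quad\mbox{in $\Omega\setminus\mathcal B$},\qquad G=0\quad\mbox{on $\p\Omega$},\qquad G=1\quad\mbox{on $\p\mathcal B$}.$$
A barrier near $\p\mathcal B$ and Harnack's inequality give $G\ge c(\eps)$ on $\{d\ge\eps\}\setminus\mathcal B$.

By Lemma \ref{lower} and the arithmetic-geometric mean inequality,
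$$\tfrac12\Delta u+K|\nabla B|^2=\operatorname{tr}\left[D^2u\,(\tfrac12I+K\,D_yB\otimes D_yB)\right]\ge cK^{1/2}\quad\mbox{in $\Sigma_\delta$}.$$
We increase $K$ and decrease $\delta$, both still universal, so that $L^*B\le0$ in $\Sigma_\delta$ and $\Sigma_\delta\cap\mathcal B=\emptyset$. By \eqref{conj} and \eqref{AB1}, the function $N\min\{B,\delta/8\}$, continued as $N\delta/8$ outside $\Sigma_\delta$, is superharmonic in $\Omega$. It is at least $c$ on $\mathcal B$, and therefore
\begin{equation}\label{hopf}
NB\ge cG\quad\mbox{in $\Sigma_\delta$}.
\end{equation}

Next we introduce conformal coordinates at a boundary point $z$, normalized by \eqref{norm}. Near $0$ we parametrize $\p\Omega$ by $s=y_1$:
$$x=X(s),\qquad y=Y(s)=(s,Y_2(s)),\qquad|s|<r,$$
with $r$ small and universal. These curves depend only on the data, and $X'(0)=Y'(0)=e_1$. We write $e(s)=X'(s)\cdot Y'(s)$, so that $e\sim1$ and $e(0)=1$.

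\begin{lem}[Conformal charts]\label{chart}
There is an orientation preserving conformal map $x(\xi,\eta)$ from the half-plane $\{\eta>0\}$ onto a subdomain of $(\Omega\setminus\mathcal B,g)$, continuous up to $\{\eta=0\}$, with the following properties.

(a) It is smooth up to $[-2,2]$, where $x=X(s(\xi))$ with $s(0)=0$ and $s'>0$. For each $\eps>0$ there is $t_\eps>0$, depending only on $\eps$ and universal constants, such that $|s|\le\eps$ on $[-t_\eps,t_\eps]$.

(b) On $[-1,1]$ we have $G_\eta\sim1$ and $\|G_\eta\|_{C^2}\le C$.

(c) The harmonic function $\psi:=Ny_1$ satisfies
$$\int_{|\xi|>R}\frac{\psi(\xi,0)}{\xi^3}\,d\xi\ge c\qquad\mbox{for all $0<R\le c$}.$$
\end{lem}

\begin{proof}
The map $x\mapsto(u_1(x),x_2)$ is a homeomorphism of $\R^2$ which agrees with $(\varphi_1,x_2)$ outside $\Omega$. So the image of $\Omega$ depends only on the data, and in the square $(-r,r)^2$ it is the region above the graph of $X_2$. Hence
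$$\mathcal D:=\{x\in\Omega:\ |u_1|<r,\ |x_2|<r\}$$
is a Jordan domain, and its boundary contains the arc $\Gamma=X((-r,r))$. On $\p\mathcal D$ the function $y_1=u_1$ vanishes only at $0$ and at one point $q$ with $q_2=r$.

In $\mathcal D$ we have $u\le x\cdot Du\le Cr$, so $\mathcal D\cap\mathcal B=\emptyset$ by Theorem \ref{loc} if $r$ is small. By \eqref{above} and convexity, $|u_1|\le C|x|^{1/2}$ near $0$. Thus $\mathcal D$ coincides with $\Omega$ in $B_{4r_1}$ for a small universal $r_1$. Set $p=r_1e_2$.

Map the unit disc conformally onto $(\mathcal D,g)$, preserving orientation, with $0\mapsto p$ and $1\mapsto0$. This map is a homeomorphism of the closures and a diffeomorphism up to $\Gamma$. Its Dirichlet integral is $\int_{\mathcal D}N^2\Delta u$, which is bounded by Lemma \ref{lower} and \eqref{energy}.

By the Courant-Lebesgue lemma, for small $\eps$ there is $t\in(c(\eps),1/2)$ such that the image of the arc $\{|\zeta-1|=t\}$ has length less than $\eps$. This crosscut of $\mathcal D$ meets the segment $[0,p]$, on which $\dist(x,\p\mathcal D)=|x|$. So it lies in $B_{2\eps}$ and ends on $\Gamma$. Together with a subarc of $\Gamma$ it encloses a part of $\mathcal D$ that lies in $B_{C\eps}$. This part does not contain $p$, so it is the image of $\{|\zeta-1|<t\}$.

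In particular the preimage of $q$ is at distance at least $c$ from $1$. We pass to the half-plane by a M\"obius map which sends $1$ to $0$ and the preimage of $q$ to $\infty$. After a dilation (a) holds, and $p$ corresponds to a point in a universal compact subset of $\{\eta>0\}$.

Since $0\le G\le1$, $G(p)\ge c$ and $G=0$ on $[-2,2]$, the Poisson formula gives (b).

In $B_{r_1/2}(p)$ we have $N\ge c$ and $u_{11}\ge c$, so $|\psi|\ge c$ somewhere in this ball. By Harnack's inequality the Poisson integral of $|\psi|$ is at least $c$ at $p$. As $|\psi|\le C$, it follows that $\int_{c<|\xi|<C}|\psi|\,d\xi\ge c$. The choice of the point at infinity ensures $\xi\psi\ge0$ on the whole real line, and (c) follows.
\end{proof}

Let $J(a_1,a_2)=(-a_2,a_1)$. Rotation by a right angle in the metric $g$ is given by $N^2J\,D^2u$. Hence $x_\xi=-N^2Jy_\eta$, and on $[-2,2]$ this becomes
\begin{equation}\label{CR}
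Ny_\eta=m\,\big(-X_2'(s),X_1'(s)\big),\qquad m:=\frac{s'}N.
\end{equation}
To compare different charts we use the function $\kappa:=|\nabla G|^{-1}$, which is defined on all of $\p\Omega$. The conformal factor of $g$ on $[-2,2]$ is $x_\xi\cdot y_\xi=e(s)s'^2$, so
\begin{equation}\label{kappa}
\kappa=\frac{e(s)^{1/2}\,s'}{G_\eta}\sim s'\quad\mbox{on $[-1,1]$}.
\end{equation}
We also need two consequences of the Poisson formula. If $f$ is bounded and harmonic in the half-plane and smooth up to $[-2,2]$, then for $|\xi|<2$
\begin{equation}\label{P}
\pi f_\eta(\xi)=\int_\R\frac{f(t)-f(\xi)}{(t-\xi)^2}\,dt,\qquad
\pi f_{\xi\eta}(0)=2\int_\R\frac{f(t)-f(0)-tf_\xi(0)}{t^3}\,dt.
\end{equation}
Here and below singular integrals are principal values.

\begin{lem}\label{ratio}
In every chart we have $s'\le C$ on $[-1,1]$, and
$$m(0)\sim1,\qquad|m(\xi)-m(0)|\le C|\xi|^{3/4}\quad\mbox{for $|\xi|\le1/2$}.$$
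In particular $\kappa\sim N$ on $\p\Omega$.
\end{lem}

\begin{proof}
Fix $|\xi|\le1/2$ and let $\sigma=s(\xi)$. The harmonic function
$$f^\sigma=N\left[y_2-Y_2(\sigma)-Y_2'(\sigma)(y_1-\sigma)\right]$$
vanishes at $(\xi,0)$, and by \eqref{CR} its normal derivative there is $e(\sigma)m(\xi)$. For $|t|\le1$ Taylor's formula gives $f^\sigma(t)=N(t)\,\Theta(\sigma,s(t))\,(s(t)-\sigma)^2$, where $\Theta$ is smooth and depends only on the data. By \eqref{P},
\begin{equation}\label{meq}
\pi e(\sigma)m(\xi)=\int_{-1}^1N(t)\,k(\xi,t)\,dt+\int_{|t|>1}\frac{f^\sigma(t)}{(t-\xi)^2}\,dt,
\end{equation}
where
$$k(\xi,t)=\Theta(s(\xi),s(t))\Big(\frac{s(t)-s(\xi)}{t-\xi}\Big)^2.$$
By Lemma \ref{lower}, the functions $N$, $f^\sigma$ and $\p_\sigma f^\sigma$ are bounded by $C$.

First take the chart at a point where $\kappa$ attains its maximum $\bar\kappa$. By \eqref{kappa} we have $|s(t)|\le C\bar\kappa|t|$ on $[-1,1]$. Using \eqref{meq} and Lemma \ref{chart}(a),
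$$c\bar\kappa\le N(0)m(0)\le C+\frac C{t_\eps}+C\int_\R\frac{\min\{\eps,\bar\kappa|t|\}^2}{t^2}\,dt\le C(\eps)+C\eps\bar\kappa.$$
For small $\eps$ this gives $\bar\kappa\le C$. Hence $s'\le C$ on $[-1,1]$ in every chart.

It follows that $|k|\le C$ and $|\p_\xi k|\le C|t-\xi|^{-1}$, and that the last term in \eqref{meq} is Lipschitz in $\xi$. So $m\le C$, and splitting the first integral at $|t|=2|\xi|$ we get $|m(\xi)-m(0)|\le C|\xi|\log(1/|\xi|)$.

Finally, both sides of \eqref{hopf} vanish on $\p\Omega$. We compare their $\eta$ derivatives at $0$, and \eqref{CR} gives $Cm(0)\ge G_\eta(0)\ge c$.
\end{proof}

\begin{lem}[Upper bound]\label{upper}
We have $N\ge c$, that is $\det D^2u\le C$ in $\Omega$.
\end{lem}

\begin{proof}
Take the chart at a point where $N\kappa$ attains its minimum on $\p\Omega$. Put $N_0=N(0)$ and $s_0=s'(0)$, so that $s_0\sim N_0$. Since $N$ is harmonic and $N\kappa\sim N^2$ on $\p\Omega$, it is enough to prove $N_0\ge c$.

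Define $\alpha$, $\beta$ on $[-1,1]$ by
$$N=N_0(1+\alpha),\qquad s'=s_0(1+\beta).$$
A bar will denote the mean over the interval between $0$ and $\xi$. Then $s=s_0\xi(1+\bar\beta)$ and
$$\psi-\xi\psi_\xi(0)=N_0s_0\,\xi\,(\alpha+\bar\beta+\alpha\bar\beta).$$
By \eqref{CR} we have $\psi_\eta=sN_\eta-X_2'(s)\,m$ on $[-2,2]$. Since $s(0)=0$ and $X_2'(0)=0$,
$$\psi_{\xi\eta}(0)=s_0\left(N_\eta(0)-X_2''(0)\,m(0)\right).$$
We express $\psi_{\xi\eta}(0)$ and $N_\eta(0)$ by \eqref{P}, and split the integrals at $|\xi|=R$, with $R$ small. As $N$ and $m(0)$ are bounded, we obtain
$$N_0s_0\int_{-R}^R\frac{\alpha+2\bar\beta+2\alpha\bar\beta}{\xi^2}\,d\xi+2\int_{|\xi|>R}\frac\psi{\xi^3}\,d\xi\le\frac{Cs_0}R.$$
Since $(\xi\bar\beta)'=\beta$, an integration by parts gives
$$\int_{-R}^R\frac{2\bar\beta}{\xi^2}\,d\xi=\int_{-R}^R\frac\beta{\xi^2}\,d\xi-\frac{\bar\beta(R)+\bar\beta(-R)}R,$$
and $s_0|\bar\beta|\le C$ because $s'\le C$. With Lemma \ref{chart}(c) we arrive at
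\begin{equation}\label{ineq}
N_0s_0\,I+c\le\frac{CN_0}R,\qquad I:=\int_{-R}^R\frac{\alpha+\beta+2\alpha\bar\beta}{\xi^2}\,d\xi.
\end{equation}
We claim that $I\ge-C$ for a small universal $R$. Then \eqref{ineq} gives $c\le CN_0+CN_0^2$, and the lemma follows.

The minimality of $N\kappa$ at $0$ and \eqref{kappa} imply
$$1+\frac{\alpha+\beta}2\ge\big((1+\alpha)(1+\beta)\big)^{1/2}\ge\Big(\frac{G_\eta(\xi)}{G_\eta(0)}\Big)^{1/2}e(s)^{-1/4}.$$
We expand the right side in $(\xi,s)$, using Lemma \ref{chart}(b) and $|s|\le C|\xi|$. This yields constants $a_i$ with $|a_i|\le C$ such that
$$\gamma:=\alpha+\beta-a_1\xi-a_2s+a_3\xi^2\ge0\quad\mbox{on $[-1,1]$}.$$
The function $\gamma$ is smooth and vanishes at $0$, so $I_0:=\int_{-R}^R\gamma\,\xi^{-2}d\xi$ is finite. By Fubini's theorem $\int_{-R}^R\bar\gamma\,\xi^{-2}d\xi\le I_0/2$.

Let $\omega=|\xi|^{3/4}$. Since $(1+\beta)/(1+\alpha)=m/m(0)$, Lemma \ref{ratio} gives
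$$|\alpha-\beta|\le C\omega(1+|\alpha|),\qquad\mbox{while}\quad|\alpha+\beta-\gamma|\le C\omega.$$
For small $R$ it follows that $\alpha$ and $\beta$ both equal $\gamma/2+O(\omega(1+\gamma))$ on $[-R,R]$. Hence both lie between $-C\omega$ and $\gamma+C\omega$, and $\bar\beta$ lies between $-C\omega$ and $\bar\gamma+C\omega$. Therefore
$$\alpha\bar\beta\ge-C\omega(\gamma+\bar\gamma+\omega),\qquad|s-s_0\xi|\le C\omega(\bar\gamma+\omega),$$
and
$$\alpha+\beta+2\alpha\bar\beta\ge\gamma+(a_1+a_2s_0)\,\xi-C\omega(\gamma+\bar\gamma+\omega).$$
The linear term does not contribute to the principal value, and $\omega^2\xi^{-2}$ is integrable. Thus $I\ge(1-CR^{3/4})I_0-C$, which proves the claim.
\end{proof}

Let $F(H)=(\det H)^{1/4}$. For $H>0$ and symmetric $E$,
\begin{equation}\label{conc}
\frac{D^2F(H)[E,E]}{F(H)}=\frac{(\operatorname{tr}H^{-1}E)^2}{16}-\frac{\operatorname{tr}\big((H^{-1}E)^2\big)}4\le-\frac{\operatorname{tr}\big((H^{-1}E)^2\big)}8.
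\end{equation}
Equation \eqref{AM} is $\p_{ij}F^{ij}(D^2u)=0$, or
\begin{equation}\label{nondiv}
F^{ij,kl}(D^2u)\,u_{ijkl}=-F^{ij,k l,ab}(D^2u)\,u_{kli}\,u_{abj}.
\end{equation}
By \eqref{conc} it is strongly elliptic as long as $D^2u$ stays in a compact set of positive matrices.

\begin{lem}\label{C3}
We have $cI\le D^2u\le CI$ and $|D^3u|\le C$ in $\overline\Omega$.
\end{lem}

\begin{proof}
Let $p\in\Omega$, $d=d(p)$, and let $z$ be a nearest boundary point. By Lemmas \ref{lower}, \ref{upper} and the second part of Theorem \ref{loc}, the function $d^{-2}(u-l_z)(p+dx)$ satisfies the hypotheses of Lemma \ref{known}. Hence
$$cI\le D^2u\le CI,\qquad|D^3u|\le C/d.$$

Suppose that there are solutions $u^k$, whose data $\varphi^k$ obey the same bounds, such that $\mu_k:=\max|D^3u^k|\to\infty$. The maximum is attained within distance $C/\mu_k$ of some $z_k\in\p\Omega$. The functions
$$v^k(x)=\mu_k^2\,(u^k-\varphi^k)(z_k+x/\mu_k)$$
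vanish on the rescaled boundary together with their gradients, and their second and third derivatives are uniformly bounded. By \eqref{nondiv} they solve strongly elliptic equations with Lipschitz coefficients and bounded right hand sides. So they are locally bounded in $W^{4,q}$ up to the boundary for every $q<\infty$, by \cite{ADN}.

After a rotation, a subsequence converges locally in $C^3$ to a function $v$ on $\{x_2\ge0\}$ with $D^3v\not\equiv0$. It satisfies
$$\p_{ij}F^{ij}(H+D^2v)=0,\qquad v=|Dv|=0\quad\mbox{on $\{x_2=0\}$},$$
where $H$ is a constant matrix and $cI\le H+D^2v\le CI$.

The derivative $\zeta=v_1$ has zero Cauchy data, satisfies $|D\zeta|\le C$, and is a weak solution of $\p_{ij}(F^{ij,kl}\zeta_{kl})=0$. We use Widman's hole filling argument. Test the equation with $\chi^4\zeta$, where $\chi$ is a cutoff between $B_R$ and $B_{2R}$. By \eqref{conc},
$$\int_{B_R^+}|D^2\zeta|^2\le C\int_{B_{2R}^+\setminus B_R^+}\left(R^{-2}|D\zeta|^2+R^{-4}\zeta^2\right).$$
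The right side is bounded, so $D^2\zeta\in L^2$. By Poincar\'e's inequality it is also at most $C\int_{B_{2R}^+\setminus B_R^+}|D^2\zeta|^2$, which tends to $0$ as $R\to\infty$.

Thus $\zeta=0$ and $v=v(x_2)$. The equation now says that the bounded function $(\det(H+D^2v))^{-3/4}$ is affine in $x_2$. So it is constant and $D^3v\equiv0$, a contradiction.
\end{proof}

\noindent{\it End of proof of Theorem \ref{main}.}
Consider \eqref{AM}, \eqref{BC} with the data
$$\varphi^t=(1-t)\frac{|x|^2}2+t\varphi,\qquad0\le t\le1.$$
Let $\mathcal T$ be the set of $t$ for which there is a solution in $C^\infty(\overline\Omega)$ with positive Hessian in $\overline\Omega$. It contains $0$.

The universal constants can be taken independent of $t$. Lemma \ref{C3}, equation \eqref{nondiv} and the estimates of \cite{ADN} bound the solutions first in $W^{4,q}(\Omega)$ and then in every $C^k(\overline\Omega)$. Since also $D^2u\ge cI$, the set $\mathcal T$ is closed.

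By \eqref{conc}, the linearized operator $\zeta\mapsto-\p_{ij}(F^{ij,kl}\zeta_{kl})$ is coercive on $H_0^2(\Omega)$. It is therefore an isomorphism from the functions in $C^{4,\alpha}(\overline\Omega)$ with zero Cauchy data onto $C^\alpha(\overline\Omega)$. The implicit function theorem and Schauder theory show that $\mathcal T$ is open. Hence $1\in\mathcal T$.

Any solution belongs to $\mathcal S$, so uniqueness follows from Corollary \ref{cor}, which we prove next for an arbitrary solution $u$. \qed

\medskip
\noindent{\it Proof of Corollary \ref{cor}.}
Let $v\in\mathcal S$, and extend it by $\varphi$. For $z\notin\overline\Omega$ we have $v\ge l_z$. Otherwise $v-l_z$ would have an interior minimum in $\Omega$, and $D\varphi(z)\notin D\varphi(\overline\Omega)$ would be a subgradient of $v$ there. By continuity $v\ge l_z$ also for $z\in\p\Omega$. So the extension has a local supporting plane at every point, and it is convex.

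The measure $D^2(v-u)$ is supported in $\overline\Omega$, and $\p_{ij}F^{ij}(D^2u)=0$ there. Hence
$$\int_{\overline\Omega}F^{ij}(D^2u)\,d(v-u)_{ij}=0.$$
The singular part of this measure is nonnegative, and the concavity of $F$ gives $\mathcal A(v)\le\mathcal A(u)$. If equality holds, the singular part vanishes and $D^2v=D^2u$ almost everywhere by \eqref{conc}. Then $v=u$. \qed

\end{document}
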